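\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}
\title{Detecting laminar 3-manifolds is in NP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that deciding whether a closed orientable 3-manifold contains an essential lamination is in NP. This answers a question of Agol and Li. The proof rests on a finite criterion for a branched surface to fully carry a lamination.
\end{abstract}

\section{Introduction}

A 3-manifold is \emph{laminar} if it contains an essential lamination in the sense of Gabai and Oertel \cite{GO}. Haken manifolds are laminar, and Jaco and Oertel \cite{JO} showed how to recognize them. Fenley \cite{Fe} found hyperbolic manifolds that are not laminar. Agol and Li \cite{AL} proved that being laminar is decidable, using normal form for laminations and Li's theorem on sink disks \cite{Li}. Their algorithm runs two unbounded searches side by side and comes with no estimate of its running time. They asked whether the problem is in NP. Several problems about compact surfaces have since been placed in NP \cite{AHT,La1,La2,Ba}, but we know of no earlier bound on the complexity of this one.

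We answer the question affirmatively for all triangulations of closed orientable 3-manifolds (Theorem \ref{main}). In particular, one can decide whether a manifold with $n$ tetrahedra is laminar in time $2^{\poly(n)}$.

The main difficulty is to certify that a branched surface fully carries a lamination. Gabai \cite{Ga} asked when this happens, and Li \cite{Li} and Zannad \cite{Za} gave sufficient conditions. We give a condition which is always sufficient, and which is also necessary for the branched surfaces that we need (Theorem \ref{criterion}). It asks for a positive and a negative system of monotone step functions along the edges. These may have exponentially many steps, but a minimal system has a short description.

The two systems are discrete analogues of a positive and a negative contact structure. Eliashberg and Thurston \cite{ET}, Bowden \cite{Bo}, and Kazez and Roberts \cite{KR} approximate foliations by such pairs. The work closest to ours is the converse due to Massoni \cite{Ma}, which builds on Colin and Firmo \cite{CF}, and its extension by Massoni and Zung \cite{MZ}. Those results concern cooriented foliations. Our construction is different, applies to laminations, and needs neither a coorientation nor a tightness hypothesis. Contact structures carried by branched surfaces were studied by Oertel and \'Swi\k{a}tkowski \cite{OS}. Our way of removing steps is modelled on the removal of bypasses in \cite{CGH} and on the extremal monotone maps of \cite{CW}.

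Section 2 states the criterion, and Sections 3 and 4 prove it. Section 5 finds an essential branched surface with a description of polynomial size, and Section 6 assembles the certificate.

\section{Staircases on branched surfaces}

Throughout, $M$ is a closed, connected, oriented 3-manifold, and branched surfaces have generic branch locus. We use the terminology of \cite{GO,AL}. A \emph{region} of $B$ is a component of $M-int(N(B))$. We call $B$ \emph{incompressible} if
\begin{enumerate}
\item[(a)] its regions are irreducible, and $\partial_hN(B)$ is incompressible in them and has no sphere component;
\item[(b)] no region contains a monogon;
\item[(c)] $B$ has no disk of contact.
\end{enumerate}

\begin{theorem}[Gabai--Oertel \cite{GO}]\label{go}\
\begin{enumerate}
\item A sublamination of an essential lamination is essential. A laminar manifold is irreducible and has infinite fundamental group.
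\item Every essential lamination is fully carried by a branched surface which fully carries only essential laminations.
\item A lamination fully carried by an incompressible branched surface is essential unless it has a Reeb component, that is, a solid torus bounded by a leaf whose interior meets the lamination in planes of a Reeb foliation.
\end{enumerate}
\end{theorem}

The last part is their version of Novikov's theorem.

Triangulate $B$ with the branch locus in the 1-skeleton. Collapse each annulus of $\partial_vN(B)$ to a curve, called a \emph{cusp}. Let $I_v$ be the fiber over a vertex $v$. An edge $e$ or face $f$ containing $v$ determines a subinterval $I_{e,v}$ or $I_{f,v}$. We omit $v$ when it does not matter. The \emph{marks} of $I_v$ are its endpoints and cusp points. The marks of an edge are the endpoints of its interval and, for a branch edge, its cusp point. A branch edge has two faces on one side and one face on the other, the \emph{maw side}.

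A choice of upward direction on the fibers orients $B$ locally, and so defines left, right and counterclockwise. Our definitions will not depend on this choice.

A \emph{connection} $F$ assigns to each edge $e=vw$ a homeomorphism $F_e\colon I_{e,v}\to I_{e,w}$ matching corresponding marks. It is \emph{flat} if its holonomy around each face is trivial. A flat connection is the holonomy of a foliation of $N(B)$ transverse to the fibers. Splitting open the leaves through the cusps gives a lamination, and filling in the gaps of a lamination gives such a foliation. So $B$ fully carries a lamination if and only if it has a flat connection.

\begin{definition}
A \emph{staircase} on an edge $e$ directed from $v$ to $w$ is a nondecreasing function $F_e\colon I_{e,v}\to I_{e,w}\cup\{\pm\infty\}$ with finitely many values. Its \emph{steps} are its jump points in $I_{e,v}$ and its finite values in $I_{e,w}$. A \emph{chord} is a pair $(x,y)\in I_{e,v}\times I_{e,w}$, neither of which is a step. For a \emph{positive} staircase, the chord \emph{points left} if $y>F_e(x)$ and \emph{points right} otherwise. For a \emph{negative} staircase the rule is reversed.
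\end{definition}

We regard a staircase as this assignment of sides of $e$ to chords. Its sign is then independent of the direction of $e$ and of the upward direction.

\begin{definition}
A positive or negative \emph{system} is a staircase of that sign on each edge, such that in each $I_v$ the steps of different edges are distinct from each other and from the marks. A \emph{sink} in a face $f$ is a choice of points of $I_{f,v}$, one for each vertex $v$ of $f$, such that all three chords point toward $f$. The chords joining corresponding marks coorient the edges of the induced triangulation of $\partial_hN(B)$. We call this coorientation the \emph{boundary flow}. The system is \emph{admissible} if it has no sink, each cusp chord points to the maw side, and the boundary flow has no directed cycle of faces. A \emph{staircase pair} consists of an admissible positive system and an admissible negative system with the same boundary flow.
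\end{definition}

Call $B$ \emph{unmeasured} if no lamination fully carried by $B$ has a nonzero invariant transverse measure, with any support. This holds, for example, if $B$ carries no closed surface.

\begin{theorem}\label{criterion}
Let $B$ be a triangulated branched surface in $M$.
\begin{enumerate}
\item If $B$ has a staircase pair, then it fully carries a lamination.
\item If $B$ is unmeasured, has no disk of contact, and fully carries a lamination, then it has a staircase pair.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{np}
Deciding whether a triangulated branched surface has a staircase pair is in NP.
\end{proposition}

\begin{proof}
Guess the boundary flow. By symmetry it is enough to treat positive systems. Take an admissible one with this boundary flow and with the fewest steps. Let $e'$ and $e$ be consecutive edges of a face $f$, in counterclockwise order, meeting at $v$. We claim that their steps alternate in $I_{f,v}$.

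Suppose that $x_1<x_2$ are consecutive steps of $e$ in $I_{f,v}$ with no step of $e'$ between them. Lower $F_e$ on $(x_1,x_2)$ to the value it takes just below $x_1$. This removes steps, and some chords now point left instead of right. None of these joins marks. Indeed, a mark of $e$ in $(x_1,x_2)$ is a cusp with $f$ on its maw side, so its chord already pointed left. A new sink must lie in $f$ and use one of the changed chords. Sliding its point at $v$ to just below $x_1$ gives a sink of the old system. So the new system is admissible, a contradiction. Reversing the upward direction exchanges the roles of $e$ and $e'$, and the claim follows.

In each interval between consecutive marks of $I_v$, order the edges by their lowest steps. Rearrange the steps in rounds: the first steps of all the edges in this order, then the second steps, and so on. By the claim, this preserves the relative order of the steps of two edges of a common face. So the system stays admissible.

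Such a system is specified by the orders, by the number of steps of each edge in each interval, and by recording which staircases take the values $\pm\infty$. Guess all of this except the numbers. The matching of the numbers at the two ends of an edge is a linear condition, and so is the direction of each chord joining marks. The absence of a sink in a face involves boundedly many of the numbers. It is expressed by one of finitely many Presburger formulas, which we may take to be quantifier free. We are left with the satisfiability of a quantifier free Presburger formula of linear size, which is in NP \cite{BT}.
\end{proof}

\section{Constructing laminations}

We prove Theorem \ref{criterion}(1). We first turn the staircases into connections. We then express flatness as a finite system of equations, which we solve after enlarging the fibers.

\begin{lemma}\label{smooth}
Suppose $B$ has a staircase pair. After adding a vertex in the middle of each edge, there are piecewise linear connections $P$ and $N$ with the following properties.
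\begin{enumerate}
\item[(i)] Each edge $e$ can be directed so that $P_e\ge N_e$, with equality near its marks. We call the faces on its left \emph{upstream} and those on its right \emph{downstream}.
\item[(ii)] Each face $f$ has an open interval $J_f\subset I_f$ on which the counterclockwise holonomies of $P$ and $N$ satisfy $p>\id>n$. Outside $J_f$ both are the identity.
\item[(iii)] If $f$ is downstream of $e$, then the closure of $\{P_e\ne N_e\}$ meets $I_f$ only in $J_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each side of each mark a short collar containing no steps, with a depth coordinate. Choose small numbers $\epsilon(H)>0$, for the faces $H$ of $\partial_hN(B)$, which decrease strictly along the boundary flow.

Consider an interval between consecutive marks of an edge $e$. At each end of it, the chord joining the marks points away from some face $H$. Delete the collars of depth $\epsilon(H)$ there. Truncate the graph of the positive staircase to the remaining rectangle, and complete it by vertical segments to a monotone path between opposite corners. Let $P_e$ preserve depth on the deleted collars, and elsewhere have graph close to this path.

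Let $f$ be a face whose ends are the faces $H_0,H_1$ of $\partial_hN(B)$. Let $J_f$ be $I_f$ minus the end collars of depths $\epsilon(H_0)$ and $\epsilon(H_1)$. Every edge of $f$ preserves depth outside $J_f$. Just inside an end of $J_f$, an edge through which the boundary flow enters still preserves depth. An edge through which it leaves moves points up when traversed counterclockwise. There is an edge of the second kind because $f$ has no sink. So $p>\id$ near the ends of $J_f$.

Suppose that $p(x)\le x$ elsewhere in $J_f$, for arbitrarily good approximations. In the limit we obtain three points joined by pairs lying on or above the three paths. If one point were an end of $J_f$ then all three would be, which has been excluded. As seen from $f$, truncation lowers a staircase only at the ends of $J_f$. So the pairs lie on or above the staircases. No point is a step of both its edges, so a small perturbation gives a sink, a contradiction.

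Define $N$ in the same way, with the same collars. Just past each deleted collar, $P_e-N_e$ has the sign given by the boundary flow. Finally divide $e$ into two edges, carrying the pairs $(P_e,G)$ and $(\id,N_eG^{-1})$, where $G=\min(P_e,N_e)$. This gives (i) and preserves (ii). Property (iii) follows from the sign just noted and from the strict decrease of $\epsilon$.
\end{proof}

A curve in the $(z,\zeta)$-plane is \emph{rising} if both coordinates increase strictly along it. It is \emph{falling} if $z$ decreases and $\zeta$ increases strictly. Products of increasing homeomorphisms preserve both notions. The \emph{lens} $L_e$ of an edge is the region between the rising curves
\[
x\mapsto(x,x)\qquad\text{and}\qquad y\mapsto(P_e^{-1}y,N_e^{-1}y).
\]
Conversely, a region between two parametrized rising curves with the same endpoints determines a pair of homeomorphisms, by matching first or second coordinates.

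A \emph{slit foliation} of such a region is a foliation by falling arcs running from one curve to the other, together with finitely many disjoint rising arcs in its interior, the \emph{slits}. A \emph{filling} assigns an increasing self-homeomorphism to each slit. Regluing along the slits gives a holonomy from one boundary curve to the other. Where the curves coincide, it matches equal points. In our examples the slits will be ordered so that a reglued leaf meets each at most once.

\begin{lemma}\label{wall}
Given $e$ and $\eta>0$, there are the following objects:
\begin{itemize}
\item finitely many \emph{tiles} $\tau$ covering the interior of $L_e$, each bounded by two rising arcs parametrized by an interval $U_\tau$;
\item a rule $W_e$ turning increasing homeomorphisms $h_\tau\colon U_\tau\to U_\tau$ into a homeomorphism $I_{e,v}\to I_{e,w}$;
\item a wider lens $L_e^+$, whose pair of homeomorphisms is $\eta$-close to $(P_e,N_e)$ and equal to it outside the $\eta$-neighborhood of $\{P_e\ne N_e\}$.
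\end{itemize}
They have the following properties.
\begin{enumerate}
\item Take a filled slit foliation of $L_e$ whose slits lie in the interiors of tiles, and extend it by lines of slope $-1$. Its holonomy is $W_e(h)$, where $h_\tau$ is its holonomy across $\tau$.
\item $L_e^+$ has a slit foliation with one slit for each tile $\tau$, parametrized by $U_\tau$, whose holonomy for the filling $(h_\tau)$ is $W_e(h)$. The slits can be made disjoint from any given finite set of rising curves.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the coordinates $u=z+\zeta$ and $t=\zeta-z$. Then $L_e=\{0\le t\le T(u)\}$, where $T$ is piecewise linear and $|T'|<1$. Let $L_e^+=\{-\beta(u)\le t\le T(u)+\beta(u)\}$, with its boundary parametrized through $u$ as before. Here $\beta$ is a piecewise linear bump function with $|\beta'|<1$. It equals a small constant $\beta_0$ within $2\beta_0$ of $\{T>0\}$, and vanishes outside a slightly larger neighborhood.

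Choose $\theta,\delta\ll\beta_0$. On each line $t=k\delta$, take segments of $u$-length $(2-\theta)\delta$ centered at $u=m\delta$, for $m\equiv k \pmod 2$. Each segment is a diagonal of a hexagon, whose other four vertices are the endpoints of segments on the two adjacent lines that lie in its $u$-range. These hexagons tile the plane. Their sides either have $t$ constant, or have $|\Delta t|=\delta$ and $|\Delta u|=(1-\theta)\delta$. After multiplying $t$ by $1-2\theta$, all the sides are rising.

The tiles are the rescaled hexagons which meet the closure of the interior of $L_e$, and $U_\tau$ is the $u$-range of $\tau$. Extend each $h_\tau$ by the identity, and let $W_e(h)$ be their composition in order of increasing $k$, read in the parametrizations of $\partial L_e$. This gives (1).

Foliate $L_e^+$ by the lines on which $u$ is constant, and use the original segments of the tiles as slits. The holonomy is again $W_e(h)$. The projections of two segments to either of the $z$ and $\zeta$ axes are equal or disjoint. So a product homeomorphism, moving each coordinate by less than $\delta$, shrinks the segments into arbitrarily small neighborhoods of generic points. Take it to be the identity on coordinates away from the segments. Apply it to the part of $L_e^+$ defined with $\beta/2$ in place of $\beta$. Then rejoin the leaves to their original endpoints on $\partial L_e^+$ by straight segments. These are falling since $\delta\ll\beta_0$. They are disjoint because their endpoints move along rising curves. This gives (2).
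\end{proof}

To enlarge the fibers we use the following notion. Let $\Gamma$ be the pseudogroup generated by finitely many homeomorphisms between subintervals of a finite union of intervals. Let $\mathcal E$ be the countable set of images of their endpoints. A \emph{model} assigns a nonempty linear order $\Lambda(U)$ to each interval $U$ with endpoints in $\mathcal E$, so that subdivisions become ordered sums. It also assigns to each element of $\Gamma$ between such intervals an increasing or decreasing bijection, as appropriate, compatibly with composition and restriction. For example, a countable dense invariant set of points disjoint from $\mathcal E$ is a model.

\begin{lemma}\label{model}
There is a model by countable dense orders with the following property. Let $a\in\Gamma$ be an increasing embedding of $U$ into its interior, and let $K_a=\bigcap_n a^n(\Lambda(U))$. Then the ordered set $K_a$ with its automorphism $a$ is, up to isomorphism, independent of $a$ and $U$. Moreover $a|_{K_a}$ has a decreasing square root.
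\end{lemma}

\begin{proof}
Given a countable model $\Lambda$, an ultrapower of it is again a model. Call two new points equivalent if no point of $\Lambda$ or of $\mathcal E$ separates them. The classes are convex and are permuted by $\Gamma$. Replace each class $Y$ by the ordered sum
\[
Y+\{*\}+\overline Y+\{*\}+Y,
\]
where $\overline Y$ is $Y$ with its order reversed. Then replace every point by a copy of $\QQ$. The pseudogroup still acts, with decreasing maps reversing the five summands and acting on $\QQ$ by $-1$.

Suppose $(g^nx)_{n\ge0}$ is a strictly monotone orbit in $\Lambda$. This sequence defines a point of the ultrapower which $g$ moves within its class. So just past the end of the orbit there are now points moved up, points moved down and fixed points, in the pattern $\pm,0,\mp,0,\pm$. Pass to a countable submodel containing $\Lambda$, such points for all $g$ and $x$, and the copies of $\QQ$ at the points of $\Lambda$. Repeat the construction countably many times and take the union. An interval fixed pointwise by $g$ stays so at all later stages.

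Partition $K_a$ into \emph{blocks}. These are the convex hulls of increasing orbits, the convex hulls of decreasing orbits, and the maximal convex sets of fixed points. Each block is isomorphic to $\QQ$ with a translation by $1$, $-1$ or $0$. By construction, blocks of all three kinds lie between any two blocks. Applying the construction to the orbits of points below and above $a(U)$ shows that there are blocks, and that none is first or last. A back and forth argument now determines $(K_a,a)$ up to isomorphism. It is a variant of the generic automorphism of $\QQ$ in \cite{Tr}.

Cut $K_a$ at a fixed point. The same argument gives a decreasing bijection $\mu$ from the upper part to the lower part which commutes with $a$. Using $\mu$ on the upper part and $a\mu^{-1}$ on the lower part gives the square root.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}(1)]
Take $P,N$ from Lemma \ref{smooth}. We look for homeomorphisms $h_\tau$ such that the connection $F_e=W_e(h)$ is flat. For small $\eta$ it agrees with $P$ near the marks.

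Fix a face $f$, with vertices $v_0,\dots,v_6=v_0$ in counterclockwise order. On each edge of which $f$ is downstream, replace $(P_e,N_e)$ by the pair of $L_e^+$. By (iii), property (ii) still holds if $\eta$ is small. Transport $y\in I_{f,v_j}$ back to $v_0$ along the boundary, once by each of these two connections. This defines a rising curve $C_j$ in $I_{f,v_0}\times I_{f,v_0}$.

A product homeomorphism identifies the region between $C_{j-1}$ and $C_j$ with the part of $L_e$ or $L_e^+$ over $I_f$, where $e$ is the $j$th edge. It reverses both coordinates if the upward directions chosen for $e$ and $f$ disagree. The passage from $C_{j-1}$ to $C_j$ goes northwest if $f$ is upstream of $e$, and southeast if it is downstream. By (ii), the closing passage from $C_6$ to $C_0$ also goes southeast.

Each southeast passage has a slit foliation. For an edge, use Lemma \ref{wall}(2), with the slits disjoint from the curves $C_j$ and from the boundaries of the tiles of the northwest passages. For the closing passage, join $C_6(x)$ to $C_0(x)$ by a segment for each $x$.

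Let $R$ be a component of the complement of the curves. The passages sweep over $R$ an even number of times, in alternating directions. Pair the first sweep with the second, the third with the fourth, and so on. In each pair, copy the slit foliation of $R$ from the southeast passage to the northwest one. This gives every lens $L_e$ a slit foliation. The slit of each tile $\sigma$ is copied exactly once, into the interior of some tile $\tau$. We write $\sigma\to\tau$.

For any filling, the holonomies of the seven passages compose to the identity. To see this, consider the region between $C_0$ and $C_j$. It consists of those $R$ which have been swept an odd number of times so far. Give each of them the foliation of its current pair. Among the three regions bounded by two of $C_0,C_{j-1},C_j$, each $R$ lies in none or in exactly two, and has the same foliation in both. So their holonomies compose. By induction, the first six passages compose to the holonomy from $C_0$ to $C_6$, which the closing passage undoes. The closing passage has the identity as its holonomy.

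Let $\Psi_\tau$ be the holonomy across $\tau$. It is a function of the fillings $h_\sigma$ with $\sigma\to\tau$. By Lemma \ref{wall}, $F$ is flat provided that
\begin{equation}\label{system}
h_\tau=\Psi_\tau(h_\sigma:\sigma\to\tau)\qquad\text{for all }\tau.
\end{equation}

Each tile has exactly one successor. So the equations for the tiles not on a cycle determine their homeomorphisms recursively. Fix these. The remaining equations fall into independent cycles. Each slit lies in the interior of its tile, so substitution around a cycle leaves one equation for one unknown $h\colon U\to U$, of the following form. There are embeddings $a,b$ of $U$ into its interior. The map $h$ is prescribed from $U-a(U)$ to $U-b(U)$, and
\[
ha=bh\quad(a,b\text{ increasing})\qquad\text{or}\qquad ha=bh^{-1}\quad(a,b\text{ decreasing}).
\]
The second case occurs when the cycle reverses the upward direction, and hence the direction in which the slit is crossed.

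Let $\Gamma$ be generated by the solutions already found and by the finitely many holonomies between boundary curves, sides of tiles and slits. Pass to the model of Lemma \ref{model}. The deduction of flatness from (\ref{system}) only traced leaves through finitely many transversals, so it remains valid there.

In the first case, the equation determines $h$ outside $K_a$, as an isomorphism onto the complement of $K_b$. On $K_a$, let $h$ be a conjugacy to $K_b$. In the second case, the equation determines $h$ outside $K_{ab}$, as an isomorphism onto the complement of $K_{ba}$. On $K_{ab}$, put $h=a^{-1}\rho$, where $\rho$ is a decreasing square root of $ab$. Then $ha=a^{-1}\rho a=b\rho^{-1}a=bh^{-1}$.

We now have a flat connection on countable dense orders. Their completions are intervals, so $B$ fully carries a lamination.
\end{proof}

\section{Constructing staircases}

We prove Theorem \ref{criterion}(2). Let $B$ satisfy its hypotheses, and let $F$ be a flat connection.

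A \emph{plaque} is a face $f$ together with a point of $I_f$ and a side of that point in $I_f$. In the order topology, the plaques form a compact totally disconnected space. Each plaque has one neighbor across each edge, so the plaques fit together into transversely oriented surfaces, the \emph{leaves}. Since $B$ is unmeasured, there is no invariant measure on the plaques. In particular no leaf is compact. To \emph{thicken} a leaf is to replace it by a foliated $I$-bundle over it, which we call a band.

A \emph{level} is a face $f$ together with an interior point of $I_f$. Two levels are \emph{adjacent} if $F$ joins them across an edge. A level at the cusp of an edge has no neighbor across that edge. Adjacency generates an equivalence relation.

\begin{lemma}\label{infinite}
We can choose $F$ so that every class of levels is infinite, and so that $F$ preserves depth in suitable collars of the marks.
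\end{lemma}

\begin{proof}
A finite class is a compact surface bounded by cusp circles. Let $\nu$ be one of these circles. Let $L^\pm$ be the leaves along its upper and lower sides, containing copies $\nu^\pm$ of $\nu$. Thicken both leaves. Let $S$ be the component of $L^+-\nu^+$ on the maw side, and choose an interior height $s$ in the band over $L^+$.

If $S$ is noncompact, use product bands. Otherwise $\nu^+$ is the only boundary curve of $S$, since $L^+$ is noncompact. As $B$ has no disk of contact, $S$ has positive genus. Choose a nonseparating curve in $S$ disjoint from $\nu^-$. Across this curve, give the band a holonomy under which $s$ has an infinite orbit, bounded away from the ends of the band.

In both cases the bands have trivial holonomy along $\nu$. Cut along a vertical annulus just on the maw side of $\nu$. Reglue by a homeomorphism, supported in the bands, which takes the cusp to height $s$. If $L^+=L^-$, let it move only a part of the lower band that misses the orbit of $s$. The class of $\nu$ now contains a copy of the noncompact surface $S$, or an infinite cyclic cover of $S$. Cusp circles whose classes were already infinite are unaffected. Repeat this for the remaining circles, and then thicken the leaves containing $\partial_hN(B)$ by product bands.
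\end{proof}

A \emph{ray} is a sequence of open intervals $U_i\subset I_{f_i}$, $i\ge0$, each carried to the next by $F$ across an edge, and pairwise disjoint when they lie in the same face. The next lemma is a form of Sacksteder's alternative between holonomy and invariant measures \cite{Sa}.

\begin{lemma}\label{ray}
There are finitely many minimal sets of plaques. Every neighborhood of a minimal set $A$ contains a ray with $U_0$ meeting $A$.
\end{lemma}

\begin{proof}
The set $A$ has no isolated points, since no leaf is compact. Fix $x\in A$ and an interval neighborhood $V$ of $x$. For a clopen set $Z\subset A$, let $c_V(Z)$ be the least number of holonomy images of subintervals of $V$ needed to cover $Z$. This is finite by minimality and is invariant under holonomy. When an interval is cut in two, it is additive up to an error of $1$. If $c_V(A)$ were unbounded as $V$ shrinks, a limit of $c_V/c_V(A)$ would be an invariant measure.

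So $c_V(A)$ is bounded. By the pigeonhole principle, some fixed open interval $W$ meeting $A$ is carried by holonomies into arbitrarily small neighborhoods of $x$. Thus every leaf meeting $W$ accumulates on $A$. The leaves meeting such intervals $W$, for the various $A$, form an open cover of the space of plaques. By compactness there are finitely many minimal sets.

By minimality, a small neighborhood of $x$ is carried into $W$. So some holonomy $g$ carries $W$ into a compact subinterval which misses a point of $A\cap W$. The orbit of that point under $g^2$ converges monotonically to a plaque $q\in A$. Hence a loop in the leaf of $q$ has holonomy which moves points of $A$ arbitrarily near $q$. Decompose it into loops that visit no plaque twice. One of these has the same property. Take a small interval around a nearby point of $A$ which this loop moves. Transporting it repeatedly around the loop, in the direction that moves it toward $q$, gives the ray.
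\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}(2)]
Every component of $\partial_hN(B)$ has boundary. So we can number its faces so that each has a boundary edge or a later neighbor. Let the boundary flow point from earlier to later faces, and outward along the boundary. We construct an admissible positive system with this flow. Reversing the orientation of $M$ then gives the negative one.

We deform $F$ through connections $P$ whose counterclockwise holonomies satisfy $p\ge\id$. Call a level of $F$ \emph{closed} if $P=F$ along its three edges. We maintain the condition that every interior fixed point of $p$ is a closed level.

Choose disjoint rays for the minimal sets, with $F$ as in Lemma \ref{infinite}. They stay away from the ends of the intervals $I_f$, where the holonomy of $F$ is trivial. For each ray choose a homeomorphism $g>\id$ of $U_0$, and transport it along the ray. On the edge from $f_i$ to $f_{i+1}$, directed counterclockwise around $f_i$, compose $F$ with $g^{i+1}$. The supports are disjoint, so this defines a connection. Its holonomy is $g$ on each $U_i$ and the identity elsewhere.

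Next we describe a \emph{transfer} from a face $f$ across an edge $e$. Base the holonomy $p$ of $f$ at the start of $e$. Choose $g$ fixing the marks of $e$, with $\id\le g\le p$, and with $g<p$ wherever $p>\id$. Replace $P_e$ by $P_eg^{-1}$. The holonomy of $f$ becomes $pg^{-1}$, with the same fixed points. The holonomy on the other side of $e$ is multiplied by a conjugate of $g$. So our conditions are preserved. If a closed level is adjacent to one that is not closed, a transfer opens it, and the same can be done for a compact interval of levels at once.

An infinite class of levels has finitely many boundary edges, so it contains arbitrarily large balls in leaves. It therefore accumulates on a minimal set, and meets some $U_0$. Thus every level has a neighborhood joined to some $U_0$ by a fixed chain of edges. By compactness, finitely many transfers open all levels except those in small collars at the ends of the intervals $I_f$. We may take these transfers to be supported away from the marks of their edges. So $P$ still preserves depth very near those marks.

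Now open the collars. First transfer across each branch edge from its maw side, moving all points of the two collars of the cusp. Then take the faces of $\partial_hN(B)$ in decreasing order. From each one, transfer across the edges leading to earlier faces, moving all points of the collar and nothing far from it. Each collar has been opened by the time it is used. At the end, $p>\id$ on the interior of every $I_f$. Moreover, for small $s$, the pair of points at depth $s$ from corresponding marks lies on the side of the graph of $P_e$ prescribed by the boundary flow.

Finally, delete collars of depth $s$ at the marks of each edge. Approximate the rest of the graph of $P_e$ by a staircase, with generic steps outside those collars, so that the chords at depth $s$ keep their directions. Over a branch edge the two staircases join to form one, which is constant across the deleted collars and whose cusp chord points to the maw side. This system has the required boundary flow.

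A sink in $f$ may be assumed to avoid the collars at the ends of $I_f$, since they contain no steps of its edges. For fixed $s$ and close approximations, the inequality $p>\id$ excludes all sinks except those with a chord near a cusp having $f$ on its maw side. If these occurred for arbitrarily small $s$, their limit would give an interior point with $p(x)\le x$. So the system is admissible for small $s$.
\end{proof}

\section{Constructing small branched surfaces}

Write $M_\lambda$ for the metric completion of $M-\lambda$. Call an $I$-bundle \emph{small} if its base is compact and embeds in $\RR P^2$. The first lemma is a variant of arguments in \cite[Section 4]{AL}.

\begin{lemma}\label{guts}
Let $\lambda$ be essential. Suppose $M_\lambda=G\cup J$, where $G$ is compact, $J$ is an $I$-bundle with horizontal boundary in $\partial M_\lambda$, and $G\cap J$ is a union of vertical annuli. Suppose no component of $J$ meeting $G$ is small. Then $G$, with these annuli as its vertical boundary, satisfies (a) and (b).

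If moreover $G$ is the union of the regions of a branched surface $B$ which fully carries $\lambda$ and carries no sphere, then $B$ is incompressible.
\end{lemma}

\begin{proof}
No disk in a leaf contains a component of the horizontal boundary of $J$ adjacent to $G$. Since the leaves are $\pi_1$-injective and $M_\lambda$ is irreducible, (a) follows.

Suppose there is a monogon, and let $S$ be the base of the adjacent component of $J$. If $S$ is compact, it has a two-sided nonseparating curve. The rectangle over an arc crossing this curve once, together with two copies of the monogon, compresses $\partial M_\lambda$.

If $S$ is noncompact, extend the monogon by the strip over a proper ray. This is an end compression unless its boundary bounds a half-plane in $\partial M_\lambda$. In that case, arcs far out in the half-plane would project to freely homotopic orientation reversing loops in $S$ leaving every compact set. This is impossible, since such a loop has odd self-intersection number. So (b) holds.

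If a cusp circle bounds a disk of contact, it also bounds a disk in the adjacent leaf. That disk is not on the maw side, by the first sentence of the proof. The two disks therefore give weights for a closed carried surface with positive Euler characteristic, and $B$ carries a sphere.
\end{proof}

Splitting along small bundles gives a branched surface with a short branch locus, but its sectors may be very large. The next lemma makes them smaller. The \emph{weight} of a surface is its number of intersections with the 1-skeleton.

\begin{lemma}\label{weight}
Let $X$ be a compact orientable irreducible 3-manifold with $t$ tetrahedra. Let $F$ be a properly embedded incompressible surface with no closed component and with $-\chi(F)\le t$. Suppose $\partial F$ is normal and meets each edge at most once. Then a homeomorphism fixing $\partial X$ takes $F$ to a normal surface of weight at most $2^{\poly(t)}$.
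\end{lemma}

\begin{proof}
Choose $F$ of least weight among its images. The usual normalization does not move $\partial F$, so we may take $F$ normal. Fundamental surfaces have coordinates at most $2^{O(t)}$ \cite{HLP}. So if the lemma fails, then $F=F'+mT$, where $T$ is a nonempty closed two-sided normal surface and $m$ exceeds any prescribed bound of the form $2^{\poly(t)}$.

Put $F'$ and $T$ in general position, transverse to the fibers of the normal branched surface of $F$. Arrange that their double curves avoid the edges and that none lies in a single tetrahedron. A double curve $\gamma$ gives circles $c_0,\dots,c_m$ of $F$, lying in order on a vertical annulus $E$ of weight zero. The double curves cut $T$ into \emph{patches}, each of which has $m$ copies in $F$.

We first treat inessential circles, following \cite{JO}. Suppose $c_j$ bounds a disk $D_j$ in $F$, and let $c_k$ be adjacent to it. Either $c_k\subset D_j$, or a copy of $D_j$ together with part of $E$ is a disk meeting $F$ only in $c_k$. By incompressibility $c_k$ bounds a disk $D_k\subset F$. By irreducibility and least weight, $D_k$ weighs no more than $D_j$. So all the circles over $\gamma$ bound disks, of a common weight $w(\gamma)$.

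These disks lie on the same side of $E$. Suppose instead that $D_j$ and $D_k$ lie on opposite sides. Choose a crossing of $\gamma$ with a 2-simplex which is closest to an edge among the crossings on that type of normal arc. Follow the two sheets from this crossing to the edge. Exactly one of the two subarcs, say the one from $c_j$, lies in its disk. Then $D_k\not\subset D_j$, because otherwise $D_j-D_k$ would have positive weight. Replace $D_k$ by part of $E$ and a copy of $D_j$. This preserves the weight and creates an arc returning to the edge, so the weight can be reduced, a contradiction.

For a patch $Q$, let $\hat w(Q)$ be its weight plus a term $\pm w(\gamma)$ for each inessential boundary curve. The sign is negative when the disks lie on the side of $Q$. These terms cancel in pairs, so $\sum\hat w(Q)$ is the weight of $T$, which is positive. If all boundary curves of $Q$ are inessential, then a copy of $Q$ lies in the disk bounded by exactly one of them, because $F$ has no closed component. In that case $\hat w(Q)=0$. So some $Q$ with $\hat w(Q)>0$ has an essential boundary curve $\gamma$.

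Fix this $\gamma$, and cut $F$ along $c_0,\dots,c_m$ into \emph{pieces}. Of their $2(m+1)$ ends on $E$, at least $m$ belong to pieces of positive weight. By Euler characteristic, only $O(t)$ ends belong to pieces other than annuli with both ends on $E$.

We group these annuli into parallel families. A normal disk which is outermost in its type misses $c_1,\dots,c_{m-1}$. So only $O(t)$ pieces meet such disks. With $O(1)$ further exceptions, caused by $c_0$ and $c_m$, every other piece is normally parallel on each side to a whole piece. An annulus which is parallel to itself encloses a M\"obius band. There are only $O(t)$ of these, since joining them in pairs near $E$ gives disjoint Klein bottles, which are independent in $H_2(X;\ZZ/2)$. Thus the annuli form $k=O(t)$ families, each consisting of parallel annuli of equal weight.

For any collection of families, the union of a neighborhood of $E$ with their product regions is a circle bundle $Y$. Its base $\Phi$ is a disk with one band for each family. The surface $F\cap Y$ is the preimage of a system of disjoint arcs in $\Phi$. Let $r$ be the number of these arcs.

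There is a polynomial $q$ such that a homeomorphism fixing $\partial\Phi$ makes the arcs cross each band at most $q(k)r$ times. Indeed, by \cite{MSTW}, two systems of $O(k)$ disjoint arcs on any compact surface can be made to cross $O(k^4)$ times by a homeomorphism fixing the boundary. Apply this to the cocores of the bands and to representatives of the $O(k)$ parallel classes of essential arcs. After Dehn twists about the boundary, restoring the endpoints costs only a bounded number of further crossings per arc and band. The same bound holds for the inessential arcs. The homeomorphism lifts to $Y$ and extends to $X$ by the identity.

Start with all the families, so that $r=O(t)$. As long as some family of positive weight has at most $q(k)r$ members, discard it. Each time, $r$ is multiplied by at most $1+q(k)$. So $r$ stays below $2^{\poly(t)}$, and for large $m$ some family of positive weight is never discarded. The homeomorphism above then reduces the weight of $F$, a contradiction.
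\end{proof}

Now suppose that $M$ is laminar and not Haken. Give it a 0-efficient triangulation with $n$ tetrahedra, so that there is one vertex and its link is the only normal sphere \cite{JR}. By Brittenham \cite{Br2}, $M$ contains a normal essential lamination $\lambda$. It has no closed leaf. Let $B_0$ be the branched surface obtained by identifying its normal disks of each type, perturbed to be generic. After doubling leaves we may assume $\partial_hN(B_0)\subset\lambda$. The branched surface $B_0$ carries no sphere, since otherwise the triangles of $\lambda$ nearest the vertex would form a sphere leaf.

Let $K$ be a graph consisting of some cusp circles of $B_0$ and some of the vertical arcs joining them at double points. Let $X_K$ be its exterior. A branched surface which follows $B_0$ near $K$, and has no other branch locus, meets $X_K$ in a surface $F$ whose boundary is determined by $K$. From the disk types and $K$, we can construct in polynomial time a triangulation of $X_K$ in which this boundary is normal and meets each edge at most once.

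\begin{proposition}\label{first}
For some $K$ there is such a branched surface $B_1$ which is incompressible, carries no sphere, and fully carries an essential lamination, and for which $F$ is normal, has weight at most $2^{\poly(n)}$, and has $|\chi(F)|\le\poly(n)$.
\end{proposition}

\begin{proof}
Split $B_0$ along all the small components of the $I$-bundle $M_\lambda\cap N(B_0)$ which meet $\partial_vN(B_0)$. This deletes some cusp circles and double points, and changes the Euler characteristic by $O(n)$. The resulting $B_1$ is incompressible by Lemma \ref{guts}. The surface $F$ has no closed component.

Suppose $F$ compresses in $X_K$ along a curve $c$. The two boundary circles of the annulus of fibers over $c$ bound disks in leaves. These disks lie in $\partial_hN(B_1)$, as in Lemma \ref{guts}. Push them into the regions. With the annulus they form a sphere meeting $B_1$ only in $c$. By Reeb stability for essential laminations (see \cite[Lemma 2.1]{Br1}), this sphere bounds a ball meeting $\lambda$ in a stack of disks. The regions inside the ball are copies of $D^2\times I$. Fill them in, replacing the part of $B_1$ in the ball by a single disk. This deletes a component of $K$, creates no small bundle and no carried sphere, and preserves the polynomial bound on $\chi(F)$.

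After finitely many such moves, $F$ is incompressible. Then $X_K$ is irreducible, because the regions of $B_1$ are. Apply Lemma \ref{weight}, subdividing if necessary, and extend the homeomorphism to $M$.
\end{proof}

It remains to exclude Reeb components.

\begin{definition}
A \emph{dead end} of $B$ is a set of $D^2\times I$ regions, each with a chosen top and bottom, such that every fiber of $N(B)$ starting on a top ends on a bottom, while some fiber ending on a bottom does not start on a top.
\end{definition}

The regions of a dead end and the fibers starting on their tops form, after a slight enlargement, a submanifold $V$. Its boundary is nonempty and is carried by $B$. The fibers extend to a nonsingular flow on $V$ which points inward along $\partial V$. So if $B$ carries no sphere, then $\partial V$ consists of tori.

\begin{lemma}\label{reeb}
If $B$ is incompressible and has no dead end, then every lamination it fully carries is essential.
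\end{lemma}

\begin{proof}
We may assume that the lamination contains $\partial_hN(B)$. If it is not essential, it has a Reeb component by Theorem \ref{go}. Its complementary components in this solid torus are copies of $\RR^2\times I$. Since $B$ is incompressible, the regions of $B$ in them are $\pi_1$-injective, and so are copies of $D^2\times I$. Orient these regions by the transverse orientation of the Reeb component that points inward along its boundary. They form a dead end.
\end{proof}

The unwinding in the next proof is a quantitative version of that in \cite[Lemma 4.1]{AL}.

\begin{lemma}\label{second}
Let $B_1$ be as in Proposition \ref{first}, triangulated with $k$ faces. Splitting it along $\poly(k)$ arcs, each crossing $O(k)$ faces, gives an incompressible branched surface $B_2$ which has no dead end, carries no sphere, and fully carries a lamination.
\end{lemma}

\begin{proof}
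Fix a foliation of $N(B_1)$, transverse to the fibers, with no closed leaf. We repeatedly split along thin strips in leaves. Let $B$ be the current branched surface. Suppose it has a dead end $V$, and let $T$ be a component of $\partial V$. Call the side of $T$ facing $V$ the \emph{inner} side. A fiber of $N(B_1)$ cannot leave $V$ after entering it, so it meets $T$ at most twice. Thus $T$ inherits a triangulation with at most $2k$ faces.

As a leaf follows a path in $T$, say that it \emph{escapes} inward or outward when it reaches or passes the inner or outer boundary of the part of $N(B)$ over that path. We claim that, after a homeomorphism supported in $N(B)$, some leaf runs from an outward escape to an inward escape along a path crossing $O(k)$ faces.

Choose simple loops $a,b$ in $T$, of length $O(k)$, meeting once at a base point. In the universal cover of $T$, take a $5\times5$ block of fundamental domains centered at the base point. The points of the base fiber which escape inward over this block form a closed interval at the inner end, and they escape along paths of length $O(k)$. The same holds for outward escape. If the two intervals meet, the claim is proved.

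Otherwise the points between them form an open interval $J$, on which the holonomies $a$ and $b$ are defined and commute. Take $x\in J$. There is no torus leaf, so after exchanging or inverting $a$ and $b$ we have $x\le b(x)\le a(x)$ and $x<a(x)$. The iterates $a^i(x)$ leave $J$ in both directions, since a limit would be fixed by $a$ and $b$ and would give a torus leaf. This yields the required path, except that its middle part may wind many times around $a$.

Over $T$, vertical translation by $a$ preserves the foliation through $J$. Choose a torus there which is transverse to the fibers and to the leafwise lifts of the circles parallel to $a$. It is obtained by interpolating between a helix over $a$ and its image under $b$. Its translates bound a product $Z=T\times I$ which contains all but boundedly many of the turns.

The product $Z$ is embedded. Otherwise one leaf would follow two sheets of $T$ over a whole fundamental domain. Then $T$ would bound a twisted $I$-bundle over a Klein bottle. As $T$ is compressible, $M$ would be reducible or have finite fundamental group.

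The foliation of $Z$ is swept out from one boundary torus along $a$. Dehn twists in $Z$ in the direction of $a$ therefore reduce the winding across $Z$ to a single turn, keeping the foliation transverse to the fibers. This proves the claim.

Along the resulting path, take the last outward escape before the first inward one. It occurs at a cusp on the outer side. The leaf through that cusp stays weakly on the inner side of our leaf. So, without escaping outward, it either meets a cusp on the inner side or passes inside one. That cusp belongs to a region $W$ of the dead end. Erase any loops, and split $B$ along this arc.

If the arc meets the cusp, then $W$ is absorbed into another region or becomes an $I$-bundle over a M\"obius band. The number of $D^2\times I$ regions drops. If the arc passes inside the cusp, the regions are unchanged. A fiber now joins the top of $W$ to the side of the outer cusp that faced away from $T$. That side is not a bottom of the dead end, since otherwise the fibers containing $T$ next to it would start on a top and lie in $V$. So this pair of components of $\partial_hN(B)$ was not joined by a fiber before. The pairs joined before remain joined. The process therefore stops after $O(k^3)$ splittings.

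Conditions (a) and (b) persist at each stage. Given a new disk of contact, add the strip, and also a horizontal disk of $W$ if the arc met its cusp. This gives weights for an earlier disk of contact or a carried sphere. So (c) persists as well.
\end{proof}

\section{Recognizing laminar manifolds}

We use three algorithmic results.

First, Agol, Hass and Thurston \cite{AHT} compute the components of a normal surface, their topology and their boundary curves, in time polynomial in the number of tetrahedra and the logarithm of the weight. Their algorithm does the same for the \emph{parallelity bundle}, the $I$-bundle lying between parallel normal disks, and locates its vertical boundary \cite[Section 9]{La1}. The rest of the complement of the surface has polynomial size. Hence we can triangulate in polynomial time the union of this rest with any components of the bundle whose bases have polynomially bounded Euler characteristic.

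Second, Lackenby gives polynomial certificates that a triangulated manifold with nonempty boundary is irreducible and that a given boundary pattern is essential \cite[Theorems 1.6 and 2.5]{La2}. For a pattern of disjoint curves, \emph{essential} means that the boundary of any properly embedded disk meeting the pattern at most three times bounds a disk in the boundary which meets the pattern in at most one arc. This lets us certify (a) and (b). For a region other than $D^2\times I$, take the pattern to be the boundary of the vertical annuli. It is essential exactly when the horizontal boundary and these annuli are incompressible and there is no monogon. For a $D^2\times I$ region, it is enough to certify irreducibility. Sphere components of the horizontal boundary are detected directly.

Third, a triangulation of an irreducible manifold with infinite fundamental group becomes 0-efficient after at most linearly many crushings along normal spheres of exponential weight, discarding 3-sphere components \cite{JR,Bu}. Each crushing can be performed in polynomial time. It decomposes the manifold as a connected sum, and may lose only summands $S^3$, $\RR P^3$, $L(3,1)$ and $S^2\times S^1$. So we can certify that the final manifold is the original one, by certifying the discarded 3-spheres \cite{Sc} and comparing first homology groups.

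\begin{theorem}\label{main}
The problem of deciding whether a triangulated closed orientable 3-manifold contains an essential lamination is in NP.
\end{theorem}

\begin{proof}
There are two kinds of certificate.

\emph{The Haken case.} The certificate gives the coordinates of a nonempty two-sided normal surface $S$ with no sphere component. Cut $M$ along $S$ and remove the components of the parallelity bundle which are not small. The remainder $G$ can be triangulated in polynomial time. The certificate also shows that $G$ satisfies (a) and (b).

If $M$ is Haken, there is an incompressible $S$ of exponential weight \cite{JO,HLP}, and Lemma \ref{guts} provides the rest. Conversely, suppose the certificate is valid. Absorb the $D^2\times I$ components of $G$ into the adjacent bundles, which remain not small. The remaining annuli are incompressible on both sides, and neither side contains a monogon. Innermost disk and outermost arc arguments show that $M$ cut along $S$ is irreducible with incompressible boundary. So $S$ is an essential lamination.

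\emph{The non-Haken case.} The certificate consists of:
\begin{enumerate}
\item a certified passage to a new triangulation of $M$;
\item normal disk types, a graph $K$, and the normal coordinates of a surface $F\subset X_K$ with the prescribed boundary, no closed component and polynomially bounded Euler characteristic, which together define $B_1$;
\item a triangulation of $B_1$, and a triangulated splitting $B_2$ of it along arcs;
\item certificates of (a) and (b) for the regions of $B_2$;
\item a certificate that $B_2$ has a staircase pair.
\end{enumerate}

The verifier computes the topology of the components of $F$ and their oriented boundary curves. This identifies the triangulated complex in (3) with $B_1$, by a homeomorphism that is prescribed near $K$. The choice of homeomorphism away from $K$ does not affect the regions of $B_2$. These are obtained by attaching strips to the vertical boundary of the regions of $B_1$, so they can be triangulated in polynomial time. The verifier checks (4) and (5).

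It makes two further checks. Surfaces carried by $B_2$ with boundary on $\partial_vN(B_2)$ correspond to nonnegative integer solutions of a homogeneous linear system, and their Euler characteristic is a linear function. Linear programming verifies that it is never positive. This says exactly that $B_2$ has no disk of contact and carries no sphere. Finally, the verifier checks that there is no dead end. For each $D^2\times I$ region and each choice of its top, it follows the fibers to find all the regions that would be forced into a dead end.

If the checks succeed, then $B_2$ fully carries a lamination by Theorem \ref{criterion}(1), and this lamination is essential by Lemma \ref{reeb}.

Conversely, let $M$ be laminar and not Haken. Proposition \ref{first} and Lemma \ref{second} provide items (1)--(4), of polynomial size. Here we take the splitting arcs to be straight in each face of $B_1$, so that they cross each other only polynomially often.

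Every lamination fully carried by $B_2$ is essential, by Lemma \ref{reeb}. Suppose one of them had an invariant measure. Its support would be essential, and would be fully carried by a branched surface as in Theorem \ref{go}(2). The measure gives a positive solution of the branch equations of that branched surface, so there is a positive integer solution. This is a closed essential surface, contrary to the assumption that $M$ is not Haken. Thus $B_2$ is unmeasured. Theorem \ref{criterion}(2) and Proposition \ref{np} now provide item (5).
\end{proof}

\section{Conclusion}

The certificate does not display a lamination, or a splitting without sink disks. It records only the numbers of steps in two systems of staircases. The same argument places in NP the problem of whether a branched surface fully carries a lamination, among branched surfaces which carry no closed surface and have no disk of contact.

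We have not bounded the complexity of the second algorithm of \cite{AL}, which detects Reebless foliations. The following questions remain.
\begin{enumerate}
\item Is the existence of a Reebless foliation, or of a taut foliation, in NP?
\item Is being laminar in co-NP? Is it NP-hard?
\item Is it in NP to decide whether an arbitrary branched surface in a 3-manifold fully carries a lamination?
\end{enumerate}

\end{document}
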